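\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{exam}[proposition]{Example}
\newtheorem{mainthm}{Theorem}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\dT}{\,d\|T\|}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divr}{div}

\title[Two-Plane Tangent Cones]{Uniqueness of Two-Plane Tangent Cones to Stationary Currents in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

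\begin{document}

\begin{abstract}
Suppose that an $n$-dimensional integral cycle with bounded mean curvature has, at some point, a tangent cone made of two multiplicity one planes that meet in dimension at most $n-3$. We prove that this is the only tangent cone at that point and that it is approached at a logarithmic rate. The result applies to area-minimizing currents and to special Lagrangians, but it requires no minimizing property, no condition on the angles and no hypothesis excluding necks. The main ingredients are an Excess Improvement Lemma that holds across gaps in the density two set, and a tilt estimate obtained by applying Nance's calibrations in a family of stretched metrics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

It is not known whether a minimal submanifold, even an area-minimizing one, has only one tangent cone at each singular point. It does for two-dimensional minimizers (\cite{white}), and whenever some tangent cone has multiplicity one and an isolated singularity (\cite{aa}, \cite{simonasym}). The next case is that of a cylinder $\bC_0\times\RR^k$, where the results are confined to particular cones. For hypersurfaces there is the work of Simon (\cite{simonuniq}), Sz\'ekelyhidi (\cite{sz}) and Firester -- Tsiamis -- Wang (\cite{ftw}). In higher codimension, Simon's blow-up method (\cite{simoncyl}) gives uniqueness when points of top density occur all along the axis. Collins and Li (\cite{cl}) treat exact special Lagrangians when $\bC_0$ is integrable and has \emph{connected} link, and Y. Li (\cite{li}) has recently treated special Lagrangian cones with immersed links. For area-minimizing $n$-currents, uniqueness is also known outside an $\mathcal H^{n-2}$-null set (\cite{kw}, \cite{dms}).

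Here we consider the simplest cylinder of higher codimension, a pair of planes. Becker-Kahn (\cite{bk}) proved uniqueness of this cone for minimal two-valued Lipschitz graphs, and Becker-Kahn -- Minter -- Wickramasekera (\cite{bmw}) replaced graphicality by a topological condition. Both hypotheses make the surface fall into two graphs in a \emph{gap}, that is, in a region without points of density two. General currents do not behave in this way, since the sheets can be joined by necks such as those of Lawlor (\cite{lawlor}). We prove uniqueness in the presence of arbitrary necks. Precise statements are in Section 1; informally they are as follows.

\medskip
\noindent\textbf{Theorem 1.} \emph{If one tangent cone to an integral $n$-cycle with bounded mean curvature is a pair of multiplicity one planes meeting in dimension $k\le n-3$, then there is no other tangent cone at that point.}

\medskip
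\noindent\textbf{Theorem 2.} \emph{If the cycle is merely close to such a pair, then at each point of density at least two it has a unique tangent cone, again a pair of planes, and these points lie on a $k$-dimensional $C^1$ submanifold.}

\medskip
\noindent\textbf{Theorem 3.} \emph{Near such a pair, the density ratio satisfies a one-sided \L ojasiewicz inequality.}
\medskip

The plan comes from \cite{bk}. We compare the surface with pairs of planes whose axis is allowed to lose dimension, control each sheet by its own plane, and show that the linearized sheets are harmonic across the whole axis. The Excess Improvement Lemma (Lemma \ref{improve}) then has no second alternative to cover the gaps. Two new arguments replace the decomposition into graphs. First, we project onto one plane along three directions of the other. The second sheet is then invisible to first order, so that Stokes' theorem lets us integrate by parts on each sheet separately. Second, we construct a function on the Grassmannian whose only minima are the two planes and whose integral is a boundary term (Lemma \ref{twowell}). This bounds the size of all necks by the failure of the surface to be a cone.

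The closest relative of Lemma \ref{twowell} that we know is the trace inequality of X. Li and Wang (\cite{lw}). It concerns Lagrangian planes of a fixed phase, and is used to classify cycles asymptotic at infinity to two planes that meet at a point (see also \cite{lee}, \cite{efm}). The vector field in our density estimate is that of \cite[Lemma 3.4]{simoncyl}, and the final iteration is the usual one for a discrete \L ojasiewicz inequality (\cite{simonasym}, \cite{cm}).

We do not treat planes of higher multiplicity, varifolds that are not cycles, or the cases $k\ge n-2$. Theorems 2 and 3 are false when $k=n-2$ (Example \ref{quadric}), and we make no claim about Theorem 1 in that case.

\section{Notation and Main Theorems}

\subsection{Basic Notation}
We fix $N>n\ge3$. We write $B_r(Z)$ for an open ball in $\RR^N$, $B_r=B_r(0)$ and $\eta_{Z,r}(X)=(X-Z)/r$. A \emph{plane} is an $n$-dimensional linear subspace. The set of unit simple $n$-vectors is $\bG$, and $\Pi_\xi$, $\Pi_P$ are the orthogonal projections onto $\xi\in\bG$ and onto a plane $P$. For Radon measures we put
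\[
\bd(\mu,\nu)=\sup\Bigl\{\Bigl|\int f\,d\mu-\int f\,d\nu\Bigr| : f\in C^1_c(B_{10}),\ |f|+|Df|\le1\Bigr\}.
\]

\subsection{Cycles With Bounded Mean Curvature}
An \emph{integral cycle} in an open set is an integer multiplicity rectifiable $n$-current $T$ of locally finite mass with $\partial T=0$ there. An \emph{integrand} is a function $\Phi(X,\xi)$ on $\RR^N\times\bG$, and $T(\Phi)=\int\Phi(X,\vec T(X))\dT$. In particular, $n$-forms are integrands. We write $v^\perp=v-\Pi_{\vec T}v$. We say that $T$ has mean curvature $H$ if
\begin{equation}\label{fv}
\int\divr_T W\dT=-\int H\cdot W\dT\qquad\text{for all }W\in C^1_c .
\end{equation}
Tangent cones are those of the associated varifold, and $\Theta_T$ is the density. We use freely the monotonicity formula, the upper semicontinuity of density, the constancy theorems, and Allard's compactness and regularity theorems (\cite{allard}, \cite{simongmt}).

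Let $\mu_{Z,r}=\|(\eta_{Z,r})_\#T\|$. With $\varphi(t)=(1-t^2)_+^4$, define the smoothed density ratio
\[
\overline\Theta(Z,r)=\Bigl(\int_{\RR^n}\varphi(|x|)\,dx\Bigr)^{-1}\int\varphi(|X|)\,d\mu_{Z,r}(X).
\]

\subsection{The Angle Criterion}
Two oriented $l$-dimensional subspaces of a Euclidean space that meet only at $0$ can be written as
\begin{equation}\label{angles}
\bigwedge_{j=1}^l\bigl(\cos(\theta_j/2)\,e_j\pm\sin(\theta_j/2)f_j\bigr),\qquad 0<\theta_1\le\dots\le\theta_l\le\pi-\theta_{l-1},
\end{equation}
with $e_1,\dots,e_l,f_1,\dots,f_l$ orthonormal. The angles depend continuously on the subspaces and on the inner product. We use the following theorem of Nance (\cite{nance}; see also \cite[Chapter 7]{harvey}): \emph{if $\theta_l\le\theta_1+\dots+\theta_{l-1}$, then some constant $l$-form of comass one takes the value $1$ on both subspaces.} We do not assume that our planes satisfy this inequality.

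\subsection{Main Results}
Fix planes $P_1^0,P_2^0$ whose intersection $Y^0$ has dimension $k\le n-3$. Let $\bC^0=|P_1^0|+|P_2^0|$ and
\[
\alpha=\frac1{n+2},\qquad\gamma=\frac{\alpha}{16}.
\]
The constants $\eps_0$ and $C$ below depend only on $n$, $N$ and $\bC^0$.

\begin{mainthm}\label{one}
Let $T$ be an integral cycle with bounded mean curvature in a neighbourhood of $Z$. If $\bC^0$ is a tangent cone to $T$ at $Z$, then it is the only one, and $\bd(\mu_{Z,r},\|\bC^0\|)=O(|\log r|^{-\gamma})$ as $r\downarrow0$.
\end{mainthm}

\begin{mainthm}\label{two}
There exists $\eps_0>0$ such that the following holds. Let $T$ be an integral cycle in $B_{10}$ with $|H|\le\eps_0$ and $\bd(\|T\|,\|\bC^0\|)\le\eps_0$, and let $\mathcal D=\{Z\in\overline{B_1}:\Theta_T(Z)\ge2\}$. Then:
\begin{enumerate}
\item At each $Z\in\mathcal D$ there is a unique tangent cone $\bC_Z$. It is the sum of two multiplicity one planes that meet in dimension at most $k$.
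\item $\bd(\mu_{Z,r},\|\bC_Z\|)\le C|\log r|^{-\gamma}$ for all $Z\in\mathcal D$ and $0<r\le1/40$.
\item $\mathcal D$ is contained in the graph of a $C^1$ function $Y^0\to(Y^0)^\perp$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{three}
There exists $\eps_0>0$ such that the following holds. Let $T$ be an integral cycle in $B_{10}$ with $|H|\le\Lambda\le\eps_0$ and $\bd(\|T\|,\|\bC^0\|)\le\eps_0$, and set
\begin{equation}\label{delta}
\delta^2=\Lambda+\int_{B_9}|X^\perp|^2\dT .
\end{equation}
Then there are planes $P_i$ close to $P_i^0$ such that
\[
\int_{B_8}\dist^2(X,P_1\cup P_2)\dT\le C\delta^{1+\gamma}\qquad\text{and}\qquad\overline\Theta(0,1)-2\le C\delta^{1+\gamma}.
\]
\end{mainthm}

The hypotheses allow the gap to be the entire axis:

\begin{exam}
Let $L\subset\RR^{2l}$ be a Lawlor neck, $l\ge3$. As $\rho\downarrow0$, the special Lagrangians $\rho L\times\RR^k$ converge to a pair of planes meeting in $\RR^k$. They are smooth and connected, and have no points of density two.
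\end{exam}

The restriction on $k$ in Theorems \ref{two} and \ref{three} cannot be relaxed:

\begin{exam}\label{quadric}
For $\rho\neq0$, the complex cones $\{z_1z_2=\rho z_3^2\}\subset\RR^6$ are area-minimizing, have density two at $0$ and are not pairs of planes. As $\rho\to0$ they converge to a pair with $n=4$ and $k=2$. Products with Euclidean spaces give examples with $k=n-2$ for every $n\ge4$.
\end{exam}

After an isometric embedding, a cycle that is stationary in a smooth Riemannian manifold has locally bounded mean curvature in $\RR^N$. Hence:

\begin{corollary}
The conclusion of Theorem \ref{one} holds at interior points of area-minimizing integral currents in smooth Riemannian manifolds. In particular it holds for special Lagrangian cycles, exact or not.
\end{corollary}

\section{Gaps In The Top Density Part}

\subsection{Specific Notation}
In Sections 2 to 5 the following are in force, with $\eps$ sufficiently small.

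\subsubsection*{Hypotheses A}
\begin{enumerate}
\item $T$ is an integral cycle in $B_{10}$, $|H|\le\Lambda\le\eps$ and $\bd(\|T\|,\|\bC^0\|)\le\eps$.
\item $P=(P_1,P_2)$ is a pair of planes with $|\Pi_{P_i}-\Pi_{P_i^0}|\le\eps$.
\end{enumerate}

We write $a\lesssim b$ for $a\le Cb$. Here $C$, and also the small constant $c>0$, depend only on $n$, $N$, $\bC^0$ and any radii $R<R'$ named in the statement. We write $o(1)$ for a quantity that tends to $0$ with $\eps$, and $i'$ for the index other than $i$. Define $\delta$ by \eqref{delta}, and put
\begin{gather*}
d(X)=\dist(X,P_1\cup P_2),\qquad s(X)^2=\dist^2(X,P_1)+\dist^2(X,P_2),\\
E^2=E(P)^2=\Lambda+\int_{B_8}d^2\dT,\qquad\sigma=E^{2\alpha}.
\end{gather*}
By compactness, $E$ and $\delta$ are $o(1)$. Until Section 6 we assume that $E>0$.

The quadratic form $s^2$ has $k$ eigenvalues that are $o(1)$, and the others are at least $c$. Let $Y$ be the span of the eigenvectors for the first $k$. Then $\dist(X,Y)\lesssim s(X)$. Covering $Y\cap B_7$ by balls and using monotonicity, we obtain
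\begin{equation}\label{tube}
\|T\|(B_7\cap\{s\le\rho\})\lesssim\rho^3\qquad(0<\rho\le1).
\end{equation}

By Allard's theorem, outside a thin fixed neighbourhood of $Y^0$ the current $T$ consists in $B_9$ of two multiplicity one graphs over connected subsets of $P_1^0$ and $P_2^0$. Since $\partial T=0$, these graphs determine orientations $\xi_i^0$ of $P_i^0$ and hence $\xi_i$ of $P_i$. Only four choices are possible, so our constants will not depend on them. We define the tilt and the tilt excess by
\[
\tau(\xi)=\min_i|\xi-\xi_i|,\qquad F(R)=\int_{B_R}\tau(\vec T)^2\dT .
\]

\subsection{Decomposition Into Single-Valued Graphs}
For $x\in P_i$ let $t_i(x)=\dist(x,P_{i'})$. Let $U_i\subset P_i$ be spanned by eigenvectors for the three largest eigenvalues of the quadratic form $t_i^2$. These eigenvalues are at least $c$, because $k\le n-3$. So the orthogonal projection $x'$ of $x$ onto $U_i$ satisfies $|x'|\lesssim t_i(x)$.

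\begin{lemma}\label{graph}
There are a constant $K$ and $C^1$ functions
\[
u_i:P_i\cap B_{29/4}\cap\{t_i>K\sigma\}\to P_i^\perp,\qquad|u_i|\lesssim\sigma,\quad|Du_i|\lesssim\sigma/t_i,
\]
with the following properties. Their graphs are disjoint, positively oriented, multiplicity one pieces of $T$, and they cover $\spt T\cap B_7\cap\{s>4K\sigma\}$. On the graph of $u_i$ we have $d=|u_i|$ and $t_i/2\le s\le2t_i$, and $\tau=|\vec T-\xi_i|$ is comparable to $|Du_i|$. Moreover
\begin{equation}\label{cacc}
\int_{B_7\cap\{s>\rho\}}\tau^2\dT\lesssim\rho^{-2}E^2\qquad(4K\sigma\le\rho\le1).
\end{equation}
\end{lemma}

\begin{proof}
The lower bound on mass ratios gives $d^{n+2}\lesssim E^2$, that is $d\lesssim\sigma$, on $\spt T\cap B_{15/2}$. Let $x\in P_i\cap B_{7.4}$ have $t=t_i(x)>K\sigma$. In $B_{t/100}(x)$ the support of $T$ lies within $C\sigma$ of $P_i$. If $K$ is large, then by the compactness and constancy theorems the varifold is close, at the scale of this ball, to $m(x)|P_i|$ for an integer $m(x)\ge0$. The function $m$ is locally constant.

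Given such an $x$ in $B_{29/4}$, move it a distance $1/10$ along an eigenvector $e$ for the largest eigenvalue of $t_i^2$, chosen with $x\cdot e\ge0$. Then $t_i$ increases and ends up at least $c$, and there $m=1$ by Hypotheses A. So $m(x)=1$. Allard's theorem gives the graphs and their estimates, and the orientation propagates along the same paths. A point of $\spt T\cap B_7$ with $s>4K\sigma$ lies within $C\sigma$ of the centre of one of the balls, so it is on a graph. The pointwise assertions hold for large $K$.

Using normal vector fields in \eqref{fv} gives, for $\zeta\in W^{1,2}_0$ of the domain of $u_i$,
\begin{equation}\label{mss}
\Bigl|\int Du_i\cdot D\zeta\Bigr|\lesssim\int|Du_i|^3|D\zeta|+\Lambda\int|\zeta| .
\end{equation}
For \eqref{cacc}, take $\zeta=\chi^2u_i$, where $\chi=1$ on $B_7\cap\{t_i\ge\rho/2\}$, $\chi$ is supported in $B_{29/4}\cap\{t_i>\rho/4\}$ and $|D\chi|\lesssim\rho^{-1}$.
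\end{proof}

\subsection{Separating The Sheets Inside A Gap}
Put $V_i=U_{i'}\oplus(P_i+U_{i'})^\perp$. This is a complement of $P_i$, and the projection $\pi_i$ onto $P_i$ along $V_i$ has norm $\lesssim1$. For fixed $i$ we write
\[
X=x+z,\qquad x=\pi_iX,\qquad z=z_i\in V_i .
\]
Then $|z|$ is comparable to $\dist(X,P_i)$, and $|x'|+|z|\lesssim s(X)$. Regard oriented orthonormal coordinates $x^1,\dots,x^n$ on $P_i$ as functions of $X$. Let $dx=dx^1\wedge\dots\wedge dx^n$, and let $\widehat{dx}{}^j$ be the product omitting $dx^j$, with sign such that $dx^j\wedge\widehat{dx}{}^j=dx$. Define
\[
J_i(\xi)=\langle dx,\xi\rangle,\qquad D_i(\xi)=\bigl(\langle dz\wedge\widehat{dx}{}^j,\xi\rangle\bigr)_{j=1}^n .
\]
If $\xi_M$ is the oriented graph of a linear map $M:P_i\to V_i$, then $J_i(\xi_M)>0$ and $D_i(\xi_M)=J_i(\xi_M)M$.

For $g\in C^2(\bG)$, let $\Psi(M)=g(\xi_M)/J_i(\xi_M)$ and define the constant $n$-form
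\[
L_ig=\Psi(0)J_i+D\Psi(0)\cdot D_i .
\]
It depends linearly and boundedly on the value and the gradient of $g$ at $\xi_i$.

\begin{lemma}\label{separate}
For every $\xi\in\bG$, every $1$-form $\beta$ and every $g\in C^2(\bG)$,
\begin{gather}
|\langle\beta\wedge\widehat{dx}{}^j,\xi\rangle|\lesssim|\beta|\,|\xi-\xi_{i'}|^2,\label{sep1}\\
(J_i)^-\lesssim\tau^2,\qquad|D_i|\lesssim|J_i|^{1/2}\tau+\tau^2,\qquad1\lesssim|J_1|+|J_2|+\tau^2,\label{sep2}\\
|g-L_1g-L_2g|\lesssim\|g\|_{C^2}\,\tau^2 .\label{sep3}
\end{gather}
\end{lemma}

\begin{proof}
The projection $\pi_i$ annihilates the three-dimensional subspace $U_{i'}$ of $P_{i'}$. So $\xi$ has an orthonormal basis in which three vectors have images of size $\lesssim|\xi-\xi_{i'}|$. In each term of the expansion of $\langle\beta\wedge\widehat{dx}{}^j,\xi\rangle$, at least two of them are arguments of $\widehat{dx}{}^j$. This proves \eqref{sep1}.

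The other inequalities are trivial when $\tau\ge c$. Near $\xi_i$ we have $J_i\ge1/2$ and $|D_i|\lesssim\tau$, and $|g-L_ig|\lesssim\|g\|_{C^2}\tau^2$ by Taylor's theorem. There we also have $|J_{i'}|+|D_{i'}|\lesssim\tau^2$, by \eqref{sep1}.
\end{proof}

\subsection{Excess Relative To A Single Plane}
The next lemma shows that the distance of each sheet from its own plane does not concentrate near the axis. It plays the part of the non-concentration and single plane estimates of \cite{bk}, and it uses only that $\partial T=0$.

\begin{lemma}\label{hardy}
If $1\le R<R'\le7$ and $0<\rho\le c$, then
\[
\int_{B_R\cap\{s\le\rho\}}\Bigl(d^2+\sum_i|J_i||z_i|^2\Bigr)\dT\lesssim\rho^2\bigl(F(R')+E^2\bigr).
\]
\end{lemma}

\begin{proof}
Fix $i$, write $x=x'+y$, and let $x^1,x^2,x^3$ be the coordinates on $U_i$. Let $\lambda=(R'-R)/10$. Choose cut-off functions $\chi_1(y)$, equal to $1$ for $|y|\le R+\lambda$ and $0$ for $|y|\ge R+2\lambda$, and $\chi_2(x')$, equal to $1$ for $|x'|\le\lambda$ and $0$ for $|x'|\ge2\lambda$. Choose $C_1$ with $|x'|+|z|\le C_1s$. Let $h(z)$ be $|z|^2$ times the square of a cut-off function that is $1$ for $|z|\le C_1\rho$ and $0$ for $|z|\ge2C_1\rho$. With $w=(|x'|^2+\rho^2)^{-1}$ we have
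\[
|Dh|\lesssim h^{1/2},\qquad hw\lesssim1,\qquad w\le\divr_{x'}(wx')\le3w .
\]
The form $\eta=h\chi_1\chi_2^2w\sum_{j=1}^3x^j\,\widehat{dx}{}^j$ is supported in $B_{R'}$, and $\chi_1$ is not differentiated in $d\eta$. Put $I=\int h\chi_1\chi_2^2w|J_i|\dT$. The identity $T(d\eta)=0$ and the first inequality in \eqref{sep2} give
\[
I\lesssim F(R')+\int\chi_1\chi_2^2(hw)^{1/2}|D_i|\dT+\int_{B_{R'}\cap\{|x'|\ge\lambda\}}h\dT .
\]
By \eqref{sep2} the middle term is $\lesssim I^{1/2}F(R')^{1/2}+F(R')$. Where $|x'|\ge\lambda$ and $h\ne0$, the nearer plane is $P_i$, so $h\lesssim d^2$. Hence $I\lesssim F(R')+E^2$.

On $B_R\cap\{s\le\rho\}$ we have $h\chi_1\chi_2^2w\gtrsim\rho^{-2}|z|^2$. There also $d^2\lesssim\sum_i|J_i||z_i|^2+\rho^2\tau^2$, by the last inequality in \eqref{sep2}.
\end{proof}

\section{$L^2$ Estimates}

We now state the two estimates on which the proofs rest. They are proved in Section 5. The first bounds the tilt excess, including the part carried by necks, by the \emph{first} power of $\delta$.

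\begin{theorem}\label{tilt}
Under Hypotheses A, $F(6)\lesssim\delta+E^{2-\alpha/2}$.
\end{theorem}

The second says that the density ratio exceeds two by at most a small multiple of the tilt excess. The parameter $\kappa$ separates the angles between $P_1$ and $P_2$ that we treat as zero from the rest.

\begin{theorem}\label{density}
Under Hypotheses A, if $4K\sigma\le\rho\le\kappa\le c$, then
\[
\overline\Theta(0,1)-2\lesssim\Bigl(\kappa+\frac\rho\kappa\Bigr)F(2)+\delta\bigl(\delta+\kappa+F(2)^{1/2}\bigr)+\rho^{-2}E^2 .
\]
\end{theorem}

\section{Excess Improvement}

\begin{lemma}[Excess Improvement]\label{improve}
Assume Hypotheses A and put $Q^2=F(6)+E^2$. There is a pair of planes $P'$ with $|\Pi_{P_i'}-\Pi_{P_i}|\lesssim Q$ and
\[
E(P')^2\lesssim\delta^2+E^\alpha Q^2 .
\]
\end{lemma}

\begin{proof}
Put $\rho=\sigma^{1/2}=E^\alpha$. Fix $i$ and write $u=u_i$, $t=t_i$ and $\Omega=P_i\cap B_5$. Let $\beta$ be smooth, equal to $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Set $v=\beta(t/\rho)u$ on $\Omega$. Lemma \ref{hardy} gives $\int_{\Omega\cap\{\rho<t<2\rho\}}|u|^2\lesssim\rho^2Q^2$. On the graph we have $|x\cdot Du-u|\lesssim|X^\perp|$, and $t$ is homogeneous of degree one. Therefore
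\begin{equation}\label{vbounds}
\|v\|_{W^{1,2}(\Omega)}\lesssim Q,\qquad\|x\cdot Dv-v\|_{L^2(\Omega)}\lesssim\delta+\rho Q .
\end{equation}

\step{1}{The Sheets Are Almost Harmonic Across The Axis}
Let $h$ be harmonic in $\Omega$ with $w=v-h\in W^{1,2}_0(\Omega)$. Solve $-\Delta\zeta=w$ with zero boundary values, and extend $\zeta$ to $P_i$ with $\|\zeta\|_{W^{2,2}}\lesssim\|w\|_{L^2}$. Then $\|w\|_{L^2}^2=\int_\Omega Dv\cdot D\zeta$.

Let $\beta_2=\beta(t/2\rho)$. The function $1-\beta_2$ is supported in a tube $\{|x'|\le C\rho\}$. Apply the embeddings $W^{2,2}(\RR^3)\subset L^\infty$ and $W^{1,2}(\RR^3)\subset L^6$ on the slices parallel to $U_i$. They bound the $L^2$ norms of $\zeta$ and $D\zeta$ on this tube by $C\rho^{3/2}\|w\|_{L^2}$ and $C\rho\|w\|_{L^2}$. Hence
\[
\|(1-\beta_2)\zeta\|_{W^{1,2}}\lesssim\rho^{1/2}\|w\|_{L^2}.
\]
On the support of $\beta_2$ we have $v=u$ and $|Du|\lesssim\sigma/\rho=\rho$. So \eqref{mss} gives
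\[
\Bigl|\int_\Omega Dv\cdot D(\beta_2\zeta)\Bigr|\lesssim(\rho^2Q+\Lambda)\|w\|_{L^2}.
\]
Together with \eqref{vbounds}, these estimates show that $\|w\|_{L^2}\lesssim\rho^{1/2}Q+\Lambda$.

\step{2}{The Sheets Are Almost Linear}
The function $p=x\cdot Dh-h$ is harmonic, so it equals its convolution with a smooth radial kernel supported in $B_1$. Substitute $h=v-w$ in this convolution and integrate the term containing $Dw$ by parts. This gives $\sup_{B_4}|p|\lesssim\delta+\rho^{1/2}Q$.

If $h=\sum h_j$ is the expansion in homogeneous harmonic polynomials, then $p=\sum(j-1)h_j$. By orthogonality, the linear part $\ell_i=h_1$ satisfies
\[
\|v-\ell_i\|_{L^2(P_i\cap B_4)}\lesssim\delta+\rho^{1/2}Q,\qquad|D\ell_i|\lesssim Q .
\]
Let $P_i'$ be the graph of $\ell_i$, and let $d'=\dist(\cdot,P_1'\cup P_2')$. At points of $\spt T\cap B_3$ with $s>4\rho$ we have $d'\le|v-\ell_i|$ for the appropriate $i$. On $\{s\le4\rho\}$ we use $d'\lesssim d+Q$, Lemma \ref{hardy} and \eqref{tube}. The result is
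\begin{equation}\label{inner}
\int_{B_3}d'^2\dT\lesssim\delta^2+\rho Q^2 .
\end{equation}

\step{3}{Returning To The Original Scale}
Let $q_i=\dist^2(\cdot,P_i')$ and $q=q_1q_2/(q_1+q_2)$, with $q=0$ on $P_1'\cap P_2'$. This function is $C^1$, homogeneous of degree two and comparable to $d'^2$, and $|Dq|\lesssim q^{1/2}$. Put $I(r)=r^{-n-2}\int q\,\varphi(|X|/r)\dT$. Using $W=q\,\varphi(|X|/r)X$ in \eqref{fv}, we find
\[
r^{n+3}I'(r)=-\int\Bigl(\varphi\,X^\perp\cdot Dq+\frac{q\,\varphi'}{r|X|}|X^\perp|^2-q\,\varphi\,H\cdot X\Bigr)\dT .
\]
Hence $|I'|\lesssim I+\delta^2$ on $[3,9]$, so $I(9)\lesssim I(3)+\delta^2$. The lemma follows from \eqref{inner}, since $\Lambda\le\delta^2$.
\end{proof}

\section{Proofs of $L^2$ Estimates}

\subsection{A Function With Two Wells}

\begin{lemma}\label{twowell}
There are a symmetric matrix $A^0$ that vanishes on $Y^0$ and a constant $n$-form $\psi^0$ such that $G(\xi)=\tr(A^0\Pi_\xi)-\psi^0(\xi)$ satisfies
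\[
G(\xi_1^0)=G(\xi_2^0)=0,\qquad G(\xi)\gtrsim\min_i|\xi-\xi_i^0|^2\quad\text{for all }\xi\in\bG .
\]
\end{lemma}

\begin{proof}
Let $l=n-k\ge3$ and orient $Y^0$. Write $\xi_i^0=\nu_i\wedge\vec Y^0$, where $\nu_1,\nu_2$ are $l$-vectors in $(Y^0)^\perp$ of the form \eqref{angles}. Put $\Pi_i=\Pi_{\nu_i}$ and $S=\Pi_1-\Pi_2$. In Steps 1 and 2 we work in $(Y^0)^\perp$, and $\nu$ is a unit simple $l$-vector.

\step{1}{Stretching}
For $\lambda>0$ and a vector $w$, consider the inner product with norm $(|v|^2+\lambda(w\cdot v)^2)^{1/2}$. In it, $\nu$ has length
\[
|\nu|_w=(1+\lambda|\Pi_\nu w|^2)^{1/2}.
\]
When $w=e_l$, only the last angle changes, and $\tan(\theta_l/2)$ is divided by $\sqrt{1+\lambda}$. If $\theta_l>\theta_{l-1}$, choose $\lambda$ so that this angle becomes $\theta_{l-1}$. Otherwise choose $\lambda$ small. Because $l\ge3$ and $\theta_1>0$, the new angles satisfy Nance's inequality strictly. By continuity this remains true for all $w$ near $e_l$.

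Let $\mathcal N$ be the set of these $w$ for which $Sw\cdot w=0$. For $w\in\mathcal N$ the lengths $|\nu_1|_w$ and $|\nu_2|_w$ have a common value $a_w$. Nance's theorem gives a constant form $\psi_w$ with $\psi_w(\nu)\le|\nu|_w$, and with equality at $\nu_1$ and $\nu_2$. Thus
\[
G_w(\nu):=|\nu|_w^2+a_w^2-2a_w\psi_w(\nu)\ge(|\nu|_w-a_w)^2\gtrsim\langle\Pi_\nu-\Pi_1,w\otimes w\rangle^2,
\]
and $G_w(\nu_i)=0$. Moreover $|\nu|_w^2+a_w^2=\tr(A_w\Pi_\nu)$ for the positive definite matrix $A_w=l^{-1}(1+a_w^2)I+\lambda\,w\otimes w$.

\step{2}{Summing}
We have $Sw\cdot w=2\sum_j\sin\theta_j\,(w\cdot e_j)(w\cdot f_j)$. This quadratic form has rank $2l\ge3$, so it is irreducible. It vanishes at $e_l$, and its gradient there is not zero. So any quadratic form that vanishes on $\mathcal N$ is a multiple of it. Equivalently, the matrices $w\otimes w$ with $w\in\mathcal N$ span the orthogonal complement of $S$ in the symmetric matrices.

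Summing finitely many $G_w$, we obtain $G_0(\nu)=\tr(A^0\Pi_\nu)-\psi(\nu)$, with $A^0$ positive definite, such that
\[
G_0(\nu_i)=0,\qquad G_0(\nu)\gtrsim\min_{t\in\RR}|\Pi_\nu-\Pi(t)|^2,\qquad\text{where }\Pi(t)=(1-t)\Pi_1+t\Pi_2 .
\]
Now $\Pi(t)^2-\Pi(t)=-t(1-t)S^2$ and $\Pi_\nu^2=\Pi_\nu$. So the minimizing $t$ satisfies $|t(1-t)|\lesssim|\Pi_\nu-\Pi(t)|$, and therefore $G_0(\nu)\gtrsim\min_i|\Pi_\nu-\Pi_i|^2$. Finally,
\begin{equation}\label{even}
G_0(\nu)+G_0(-\nu)=2\tr(A^0\Pi_\nu)>0,
\end{equation}
so $G_0(-\nu_i)>0$. Hence $G_0(\nu)\gtrsim\min_i|\nu-\nu_i|^2$.

\step{3}{Adding The Axis}
Extend $A^0$ by zero on $Y^0$, and let $\psi^0$ be the product of $\psi$ with the volume form of $Y^0$. The singular value decomposition of the projection of $\xi\in\bG$ to $Y^0$ gives
\[
\xi=\nu\wedge\bigwedge_{j=1}^k(\cos\phi_j\,y_j+\sin\phi_j\,w_j),\qquad0\le\phi_j\le\pi/2 .
\]
Here the factors are orthonormal, $\nu$ and the unit vectors $w_j$ lie in $(Y^0)^\perp$, and $(y_j)$ is an oriented orthonormal basis of $Y^0$. With $J=\prod_j\cos\phi_j$,
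\[
G(\xi)=J\,G_0(\nu)+(1-J)\tr(A^0\Pi_\nu)+\sum_j\sin^2\phi_j\,A^0w_j\cdot w_j .
\]
By \eqref{even} we have $\tr(A^0\Pi_\nu)\ge G_0(\nu)/2$. So $G(\xi)\ge\frac12G_0(\nu)+c\sum_j\sin^2\phi_j$, and the lemma follows.
\end{proof}

\subsection{Linearizing Along The Two Sheets}
Call a compactly supported integrand $\Phi$ \emph{critical} if, for $i=1,2$ and every smooth $u:P_i\to P_i^\perp$, the integral of $\Phi$ over the oriented graph of $\theta u$ has zero derivative at $\theta=0$. Exact forms are critical, and so are radial functions $\chi(|X|)$.

For a symmetric matrix $A$ and a compactly supported radial function $\chi$, put
\[
\cK_{A,\chi}(X,\xi)=\chi(|X|)\tr(A\Pi_\xi)+\frac{\chi'(|X|)}{|X|}AX\cdot X .
\]
This is critical too. Indeed, in orthonormal coordinates on $P_i$ its first variation is the integral of $2\sum_jD_j(\chi\,Ae_j\cdot u)$. It differs from $\divr_\xi(\chi AX)$ only by a term containing $X^\perp$. So \eqref{fv} gives $P_i(\cK_{A,\chi})=0$ and
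\begin{equation}\label{Kid}
T(\cK_{A,\chi})=\int\Bigl(\frac{\chi'}{|X|}AX\cdot X^\perp-\chi\,H\cdot AX\Bigr)\dT .
\end{equation}

\begin{proposition}\label{master}
Let $1\le R<R'\le7$ and $4K\sigma\le\rho\le c$. Let $\Phi$ and $\Phi_0$ be $C^2$ integrands supported in $\overline{B_R}\times\bG$. Suppose that:
\begin{enumerate}
\item $\Phi$ is critical and $\|\Phi\|_{C^2}\lesssim1$;
\item $\Phi_0\ge0$ and $\Phi_0(X,\xi_1)=\Phi_0(X,\xi_2)=0$ for all $X$;
\item $\|\Phi(X,\cdot)-\Phi_0(X,\cdot)\|_{C^2(\bG)}\le m$ whenever $s(X)\le\rho$.
\end{enumerate}
Then
\[
T(\Phi)-\sum_iP_i(\Phi)\ge\int_{\{s\le\rho\}}\Phi_0(X,\vec T)\dT-C(m+\rho)F(R')-C\rho^{-2}E^2 .
\]
\end{proposition}

\begin{proof}
We subtract from $\Phi$ its linearizations along the two planes, written as forms.

\step{1}{The Linear Terms}
Fix $i$ and put $\Psi(x,z,M)=\Phi(x+z,\xi_M)/J_i(\xi_M)$. Let $a(x)+b(x)\cdot z+\sum_jc^j(x)\cdot Me_j$ be its first order Taylor polynomial at $z=0$, $M=0$. The coefficients are $C^1$ and vanish for $|x|>R$, and $\int a=P_i(\Phi)$. A first variation depends only on the normal part of the variation field. So criticality also holds for graphs of functions $P_i\to V_i$, and it says that $b=\sum_jD_jc^j$. Define
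\[
\omega_i=(a+b\cdot z)\,dx+\sum_jc^j\cdot dz\wedge\widehat{dx}{}^j .
\]

Fix a smooth $a_0$ with $\int a_0=1$, supported in $P_i\cap B_1\cap\{t_i\ge c_0\}$ for a constant $c_0>0$. Fix $\lambda>0$ with $4\lambda<\min\{c_0,R'-R\}$; we may assume that $\rho$ is much smaller than $\lambda$. The function $a-P_i(\Phi)a_0$ has integral zero. So it equals $\divr w$ for some $w\in C^1_c(P_i\cap B_{R+\lambda};\RR^n)$ with $|w|\lesssim1$. Then
\[
\omega_i=P_i(\Phi)\,a_0\,dx+d\eta,\qquad\eta=\sum_j(w^j+c^j\cdot z)\,\widehat{dx}{}^j .
\]
Let $\zeta_i(z)$ be a cut-off function equal to $1$ for $|z|\le\lambda$ and $0$ for $|z|\ge2\lambda$. The form $\zeta_i\eta$ is supported in $B_{R'}$, so
\[
T(\zeta_i\omega_i)=P_i(\Phi)\,T(\zeta_ia_0\,dx)-T(d\zeta_i\wedge\eta).
\]
On the support of $\zeta_ia_0$, the current $T$ is the graph of $u_i$. This graph projects diffeomorphically under $\pi_i$, and $\zeta_i=1$ on it, so $T(\zeta_ia_0\,dx)=1$. On the support of $d\zeta_i\wedge\eta$ we have $s\ge c$, and $T$ is the graph of $u_{i'}$. By \eqref{sep1} and \eqref{cacc} we conclude that
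\begin{equation}\label{linear}
|T(\zeta_i\omega_i)-P_i(\Phi)|\lesssim E^2 .
\end{equation}

\step{2}{The Remainder}
Put $\mathcal R=\Phi-\zeta_1\omega_1-\zeta_2\omega_2$, which is supported in $B_{R'}$. A point of $\spt T\cap B_{R'}$ with $s>\rho$ lies on the graph of some $u_i$. There $\zeta_i=1$, Taylor's theorem gives $|\Phi-\omega_i|\lesssim d^2+\tau^2$, and \eqref{sep1} gives $|\zeta_{i'}\omega_{i'}|\lesssim\tau^2$. By \eqref{cacc}, the integral of $|\mathcal R|$ over $\{s>\rho\}$ is $\lesssim\rho^{-2}E^2$.

Suppose now that $s(X)\le\rho$. Then $\zeta_1=\zeta_2=1$, and $\mathcal R$ vanishes unless $X\in B_{R+\lambda}$. Put $g=\Phi(X,\cdot)$. Hypothesis (2) implies that $L_i\Phi_0(X,\cdot)=0$. Applying \eqref{sep3} to $g-\Phi_0(X,\cdot)$ therefore gives
\[
g-L_1g-L_2g\ge\Phi_0-Cm\tau^2 .
\]
On the other hand, $L_ig=\Psi(x,z,0)J_i+D_M\Psi(x,z,0)\cdot D_i$. So by Taylor's theorem and \eqref{sep2},
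\[
|L_ig-\omega_i|\lesssim|z_i|^2|J_i|+|z_i||D_i|\lesssim\rho^{-1}|J_i||z_i|^2+\rho\,\tau^2 .
\]
Thus $\mathcal R\ge\Phi_0-C(m+\rho)\tau^2-C\rho^{-1}\sum_i|J_i||z_i|^2$ on $\{s\le\rho\}$. Integrate this, use Lemma \ref{hardy} with radii $R+\lambda<R'$, and add \eqref{linear}.
\end{proof}

\subsection{Proof of Theorem \ref{tilt}}
We first adapt Lemma \ref{twowell} to $P$. Choose a rotation $O=I+o(1)$ with $OY^0=Y$. Put $A=OA^0O^{-1}$ and $g(\xi)=\tr(A\Pi_\xi)-\psi^0(\xi)$. The value and gradient of $g$ at $\xi_i$ are $o(1)$. Hence
\[
G_P:=g-L_1g-L_2g=\tr(A\Pi_\xi)-\psi(\xi),\qquad\psi:=\psi^0+L_1g+L_2g,
\]
is within $o(1)$ of $G$ in $C^2$. By \eqref{sep3} it vanishes to first order at $\xi_1$ and $\xi_2$. The zeros of $G$ are non-degenerate minima, so $G_P\gtrsim\tau^2$.

Write the constant form $\psi$ as $\sum_j\psi_j$, where $\psi_j$ has degree $j$ in the variables of $Y^\perp$. Only $j\ge n-k>0$ occurs. Let $\eta=\sum_jj^{-1}\iota_W\psi_j$, where $W(X)$ is the orthogonal projection of $X$ onto $Y^\perp$. Cartan's formula gives $d\eta=\psi$. Moreover $|\eta|+|AX|\lesssim\dist(X,Y)\lesssim s(X)$.

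Let $6\le R<R'\le7$, and let $\chi\ge0$ be a smooth radial cut-off function equal to $1$ on $B_R$ and supported in $B_{(R+R')/2}$. Consider the critical integrand
\[
\Phi=\cK_{A,\chi}-d(\chi\eta)=\chi\,G_P+\frac{\chi'}{|X|}AX\cdot X-d\chi\wedge\eta .
\]
We have $P_i(\Phi)=0$, and $|T(\Phi)|\lesssim\delta$ by \eqref{Kid}. Proposition \ref{master} applies with $\Phi_0=\chi G_P$ and $m\lesssim\rho$. Together with \eqref{cacc} it gives
\[
F(R)\lesssim\delta+\rho^{-2}E^2+\rho\,F(R')\qquad(4K\sigma\le\rho\le c).
\]
Take $\rho=E^{\alpha/4}$ and iterate this over $8(n+2)$ equal steps from $6$ to $7$. Since $\rho^{8(n+2)}=E^2$ and $F(7)\lesssim1$, the theorem follows.\qed

\subsection{Proof of Theorem \ref{density}}
Let $e_1,\dots,e_p$ be an orthonormal basis for the span of the eigenvectors of $s^2$ with eigenvalue at most $\kappa^2$. Since $\kappa\le c$, we have $p\le k$. Put $l=n-p$, and let $B$ be the orthogonal projection onto the orthogonal complement of these vectors. Then
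\[
|BX|\le\frac{s(X)}\kappa,\qquad|e_j-\Pi_{P_i}e_j|\le\kappa,\qquad\tr(B\Pi_\xi)=l+\sum_j|(I-\Pi_\xi)e_j|^2 .
\]
Consider the critical integrand
\[
\Phi=\frac1l\cK_{B,\varphi}-\varphi(|X|)=\frac{\varphi(|X|)}l\sum_j|(I-\Pi_\xi)e_j|^2+\frac{\varphi'(|X|)}{l|X|}|BX|^2 .
\]
Fix a smooth $\beta:\bG\to[0,1]$ equal to $1$ near $\xi_1^0$ and $0$ near $\xi_2^0$, and put
\[
\Phi_0=\frac{\varphi(|X|)}l\sum_j\bigl|(I-\Pi_\xi)\bigl(\beta(\xi)\Pi_{P_1}e_j+(1-\beta(\xi))\Pi_{P_2}e_j\bigr)\bigr|^2 .
\]
Proposition \ref{master} applies with $R=1$, $R'=2$ and $m\lesssim\kappa+\rho/\kappa$. Discarding the non-negative term, we obtain
\[
\int\varphi\dT-2\int_{\RR^n}\varphi\le\frac1l|T(\cK_{B,\varphi})|+C\Bigl(\kappa+\frac\rho\kappa\Bigr)F(2)+C\rho^{-2}E^2 .
\]
Finally, $(BX)^\perp=X^\perp-\sum_j(X\cdot e_j)e_j^\perp$ and $|e_j^\perp|\lesssim\tau+\kappa$. So \eqref{Kid} gives $|T(\cK_{B,\varphi})|\lesssim\delta(\delta+\kappa+F(2)^{1/2})$.\qed

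\section{Proofs of Main Results}

\subsection{Proof of Theorem \ref{three}}
Fix $\eps$ small enough for Sections 2 to 5, and let $P$ minimize $E$ among the pairs allowed by Hypotheses A. As $\eps_0\to0$ we have $E(P)\le E(P^0)\to0$. Since $T$ is close to $\bC^0$, it follows that $P\to P^0$. If $E=0$, the constancy theorem shows that $\|T\|$ is the area measure of $P_1\cup P_2$ in $B_8$, and there is nothing to prove.

Suppose that $E>0$. By Theorem \ref{tilt}, $Q\to0$ as $\eps_0\to0$, so the pair $P'$ of Lemma \ref{improve} is a competitor for $P$. Hence
\[
E^2\lesssim\delta^2+E^\alpha\bigl(\delta+E^{2-\alpha/2}\bigr).
\]
The last term can be absorbed on the left, and we deduce that $E^{2-\alpha}\lesssim\delta$. Consequently
\[
E^2\lesssim\delta^{1+\alpha/2},\qquad\sigma\lesssim\delta^\alpha,\qquad F(6)\lesssim\delta .
\]
The first of these gives the first conclusion. For the second, apply Theorem \ref{density} with $\rho=\delta^{\alpha/8}$ and $\kappa=\delta^{\alpha/16}$. Every term on its right-hand side is $\lesssim\delta^{1+\alpha/16}$.\qed

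\subsection{Proofs of Theorems \ref{one} and \ref{two}}
Let $\eps_1$ be the constant of Theorem \ref{three}. We prove Theorem \ref{two} with $\eps_0$ much smaller than $\eps_1$, and $o(1)$ now refers to $\eps_0\to0$.

\step{1}{Monotonicity}
Let $Z\in\mathcal D$, and put $e(r)=\overline\Theta(Z,r)-2+C_0\eps_0r$. Use $W=\varphi(|X-Z|/r)(X-Z)$ in \eqref{fv}, and note that $-\varphi'(t)/t=8(1-t^2)_+^3$. For a suitable constant $C_0$ and $r\le1$, this gives
\[
re'(r)\gtrsim\eps_0r+r^{-n-2}\int_{B_{r/2}(Z)}|(X-Z)^\perp|^2\dT .
\]
In particular $e>0$, because $\Theta_T(Z)\ge2$. Put $r_j=40^{-j-1}$, $e_j=e(r_j)$ and $\Delta_j=e_{j-1}-e_j$. For $j\ge0$ and $r\in[r_{j+1},r_j]$ we obtain
\begin{equation}\label{drop}
\eps_0r+r^{-n-2}\int_{B_{10r}(Z)}|(X-Z)^\perp|^2\dT\lesssim\Delta_j .
\end{equation}
By upper semicontinuity of density, $\dist(Z,Y^0)=o(1)$. So $e_{-1}$ and $\bd(\mu_{Z,r_0},\|\bC^0\|)$ are $o(1)$.

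For $f\in C^1_c(B_{10})$, apply \eqref{fv} to the rescaled current with $W=fX$. This shows that $r\frac d{dr}\int f\,d\mu_{Z,r}$ equals $-\int X^\perp\cdot Df\,d\mu_{Z,r}$, up to an error $\lesssim\eps_0r\sup|f|$. By \eqref{drop},
\begin{equation}\label{drift}
\bd(\mu_{Z,r},\mu_{Z,r_j})\lesssim\Delta_j^{1/2}\qquad(r_{j+1}\le r\le r_j).
\end{equation}

\step{2}{Iteration}
Suppose that $\bd(\mu_{Z,r_j},\|\bC^0\|)\le\eps_1$. Apply Theorem \ref{three} to $(\eta_{Z,r_j})_\#T$ with $\Lambda=\eps_0r_j$. By \eqref{drop} it gives $e_j\lesssim\Delta_j^{(1+\gamma)/2}$, and hence $e_{j-1}\lesssim\Delta_j^{(1+\gamma)/2}$. With $\vartheta=1/(1+\gamma)$, this implies
\begin{equation}\label{loj}
e_{j-1}^{2\vartheta}\lesssim\Delta_j,\qquad\Delta_j^{1/2}\lesssim\Delta_j\,e_{j-1}^{-\vartheta}\lesssim e_{j-1}^{1-\vartheta}-e_j^{1-\vartheta}.
\end{equation}
The last expression telescopes. By \eqref{drift} and induction, the supposition holds for every $j$, and $\bd(\mu_{Z,r},\|\bC^0\|)=o(1)$ uniformly for $r\le r_0$. The first inequality in \eqref{loj} gives $e_j\lesssim j^{-1/(2\vartheta-1)}$. Therefore
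\[
\sum_{i>j}\Delta_i^{1/2}\lesssim e_j^{1-\vartheta}\lesssim j^{-\gamma/(1-\gamma)}\le j^{-\gamma}.
\]
Thus $\mu_{Z,r}$ converges in $B_{10}$ as $r\downarrow0$, at the rate stated in (2). An integral cone is determined by its weight measure in $B_{10}$, so the tangent cone $\bC_Z$ is unique.

Since $\Delta_j\to0$, the first conclusion of Theorem \ref{three} shows that $\bC_Z$ is supported on two planes close to $P_1^0$ and $P_2^0$. Such planes meet in dimension at most $k$. The multiplicities are one, by the constancy theorem and closeness to $\bC^0$. This proves (1) and (2).

\step{3}{The Density Two Set}
The set $\mathcal D$ is compact. The convergence in (2) is uniform, so $\bC_Z$ depends continuously on $Z\in\mathcal D$. Let $Y_Z$ be the $k$-dimensional space that Section 2.1 associates with the planes of $\bC_Z$. It is continuous in $Z$ and close to $Y^0$, and it contains the intersection of these planes.

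Suppose that $Z_j\ne Z_j'$ are points of $\mathcal D$ converging to $Z$, and let $\rho_j=|Z_j-Z_j'|$. Then $\mu_{Z_j,\rho_j}\to\|\bC_Z\|$. Any limit of $(Z_j'-Z_j)/\rho_j$ has density at least two in $\bC_Z$, and so lies in $Y_Z$. The same compactness argument, with Step 2, shows that every chord of $\mathcal D$ of length at most $r_0$ makes an angle $o(1)$ with $Y^0$. So does every longer chord, because $\mathcal D$ lies within $o(1)$ of $Y^0$.

Hence $\mathcal D$ is the graph of a function on a compact subset of $Y^0$. Together with the slopes of the spaces $Y_Z$, this function satisfies the hypotheses of Whitney's $C^1$ extension theorem. This proves (3).

\medskip
For Theorem \ref{one}, note that $\Theta_T(Z)=2$ and that $(\eta_{Z,r})_\#T$ satisfies the hypotheses of Theorem \ref{two} for some small $r$. So the tangent cone at $Z$ is unique, and it must be $\bC^0$. The rate follows from (2).\qed

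\end{document}
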